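\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\X}{\mathfrak X}
\newcommand{\cO}{\mathcal O}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\Exc}{Exc}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title{Existence of walls in Calabi-Yau degenerations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that a maximal degeneration of projective Calabi-Yau manifolds
has a wall, that is, a real hypersurface of SYZ tori which bound
holomorphic disks of Maslov index zero, if and only if its smooth fibers
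are not \'etale quotients of abelian varieties.
In particular, walls exist in every maximal degeneration of simply
connected Calabi-Yau manifolds.
There is no assumption on the dimension or on the central fiber.
The main step shows that the two dimensional strata of the minimal models
decide whether the second Chern class vanishes.
\end{abstract}
\maketitle

\section{Introduction}
According to Strominger, Yau and Zaslow \cite{SYZ}, a Calabi-Yau manifold
close to a maximal degeneration should be fibered by Lagrangian tori, and
its mirror should be the dual fibration, corrected by holomorphic disks.
The corrections are expected along \emph{walls}, the loci of those tori
which bound disks of Maslov index zero \cite{Au}.
In the constructions of Kontsevich-Soibelman \cite{KS} and Gross-Siebert
\cite{GS} the walls are combinatorial data.
In this paper, we determine when actual walls exist on a compact
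Calabi-Yau manifold.

Nishinou \cite[Section 4]{N} constructed walls in projective
hypersurfaces, by degenerating them into a union of hyperplanes and
deforming a disk which passes through the singular locus of the total
space. Lin \cite{L} related holomorphic disks to tropical disks on K3
surfaces, and log Calabi-Yau surfaces were treated in \cite{BCHL}.
These arguments start from an explicit degeneration or fibration.
For a general maximal degeneration, one has the minimal models, which
Nicaise, Xu and Yu \cite{NXY} showed to be toric along their one
dimensional strata. This provides the tori. But the components of the
central fiber can be singular and far from toric, and it is not clear
where a disk should come from. Indeed, for abelian varieties there is none.

We show that abelian varieties and their \'etale quotients are the only
exceptions (Theorem \ref{thm:main}). The proof has 2 parts:
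\begin{itemize}
\item A two dimensional stratum which is not \emph{flat}
(roughly, not a quotient of a toric surface) gives rise to a wall.
\item If all two dimensional strata of all minimal models are flat,
then the second Chern class of the smooth fibers vanishes.
\end{itemize}
The first part occupies Sections \ref{sec:lines} and \ref{sec:disks}.
As in \cite{N}, we deform a curve on the central fiber, but the curve may
be forced through singular points of the total space, and we have to work
with orbifolds and simultaneous resolutions.
The second part, in Section \ref{sec:flat}, is the main one.
There we show that flops of the total space cannot reach the boundary of a
stratum, and deduce by induction that every stratum is a quotient of a
toric variety. The idea of lowering the Iitaka dimension of a divisor by
subtracting the boundary is borrowed from \cite{BMSZ}, and the passage from
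Chern classes to flat sheaves from \cite{GKP, LT}.

We do not count the disks. Also, the symplectic form we use is K\"ahler,
but it is not the Ricci-flat one.

\section{Walls in a maximal degeneration}\label{sec:setting}
Let $(C,0)$ be a smooth pointed complex algebraic curve with a local
parameter $t$. We shrink $C$ around $0$ without mention.
Let $X\to C\setminus\{0\}$ be a smooth projective family of connected
$n$ dimensional manifolds $X_t$ with trivial canonical bundle, $n\geq 2$.
We assume it is \emph{maximal}, that is, the monodromy on $H^n(X_t)$ has a
Jordan block of size $n+1$.
For the language of the minimal model program (MMP), see \cite{KM, Ko}.
A finite cover is \emph{quasi-\'etale} if it is \'etale in codimension 1.

\subsection{Models and strata}
A \emph{model} is a $\Q$-factorial projective extension $\X\to C$ of $X$
such that $(\X,\Delta)$ is dlt and $K_{\X}+\Delta\sim 0$, where
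$\Delta=\sum X_i$ is the reduction of the central fiber $X_0=\sum m_iX_i$.
We make a finite base change once, so that models exist \cite{F}.
Let $\eta$ be a generator of $K_\X+\Delta$.

A \emph{stratum} $W$ is an irreducible component of an intersection of
some $X_i$. The strata are the log canonical (lc) centers, and they are
normal. Let $D_W$ be the union of the smaller strata in $W$, and put
$W^\circ=W\setminus D_W$. Since $K_\X+\Delta$ is Cartier, the different on
$W$ is integral. So the residue $\eta_W$ of $\eta$ has divisor $-D_W$.
The pair $(W,D_W)$ is dlt, $D_W$ is $\Q$-Cartier, and $W$ is klt.
By maximality there is a stratum of dimension 0 \cite{NX}, and then every
stratum contains one. For these facts, see \cite[Sections 4.2, 4.4]{Ko}.
In particular, a one dimensional stratum $\ell$ has
$\ell^\circ\cong\C^*$. Let $\Sigma$ be the union of the one dimensional
strata.

For $x\in X_0$, the components $X_i$ through $x$ generate a finite subgroup
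of the local class group. It defines a quasi-\'etale cover of germs
\[
(\X',x')\to(\X,x)
\]
with an abelian Galois group $\mu$, on which these components become
Cartier. We call it the \emph{local cover}, and denote inverse images in it
by a prime.

\begin{lem}\label{lem:cover}
Let $x\in W^\circ$. If $W$ is smooth at $x$, then $(\X,\Delta)$ has simple
normal crossings (snc) at $x$. In particular, this holds along $\Sigma$.
Moreover, any local cover is quasi-\'etale over each stratum.
\end{lem}
\proof
The pair $(\X',\Delta')$ is lc, and is snc at the generic points of its lc
centers, so it is dlt. Hence $W'$ is normal, and it is the complete
intersection of the components of $\Delta'$. The map $W'\to W$ has degree
$|\mu|$. It is quasi-\'etale, since $\eta_W$ pulls back to $\eta_{W'}$ and
neither vanishes. If $W$ is smooth at $x$, then $\mu$ is trivial by purity,
and the first claim follows. In particular, $\X$ is smooth at all points of
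codimension 1 of any stratum, which gives the last claim.\qed\\

The statement on $\Sigma$ is due to \cite{NXY} for reduced $X_0$.
Let $N\subset X_0$ be the closed set of points at which
$(\X',\Delta')$ is not snc. A point of $W^\circ$ lies in $N$ exactly when
$W'$ is singular.

\begin{defn}
A stratum $W$ is a \emph{toric quotient} if $W^\circ$ has a finite
quasi-\'etale cover by an algebraic torus.
A two dimensional stratum is \emph{flat} if it is a toric quotient and does
not meet $N$.
\end{defn}

\subsection{SYZ tori}
Let $O$ be either a stratum of dimension 0, or a circle $\{|z_0|=1\}$ in
$\ell^\circ$, where $\ell$ is a one dimensional stratum and
$z_0\colon\ell^\circ\cong\C^*$. By Lemma \ref{lem:cover}, there are
holomorphic coordinates $z_0,\dots,z_n$ near $O$ of the following kind.
In the first case, they are equations of the components through $O$.
In the second case, $z_0$ extends the given coordinate, and $z_1,\dots,z_n$
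are equations of the components containing $\ell$, which induce algebraic
trivializations of the conormal bundles over $\ell^\circ$.
In both cases, we can arrange
\[
t=z^m=z_0^{m_0}\cdots z_n^{m_n},
\]
where $m_0$ is just an integer in the second case.
Take a neighborhood of $O$ invariant under the rotations of the $z_i$.
On its intersection with $X_t$, we have the map
\[
\Log_t=\frac{(\log|z_0|,\dots,\log|z_n|)}{\log|t|}
\]
to $B=\{b\in\R^{n+1}\mid\langle m,b\rangle=1\}$.
The components of its fibers are $n$-tori, the \emph{SYZ tori}.
They are the complex counterparts of the fibers of the non-archimedean
SYZ fibration of \cite{NXY}.

\begin{lem}\label{lem:lag}
Let $M$ be a relatively ample divisor on $\X$. There is a K\"ahler form
$\omega$ of class $c_1(M)$ near $X_0$ such that the SYZ tori $L$ close to
$O$ are Lagrangian. They have Maslov class zero, and $\int_L\Omega_t\neq0$
for a holomorphic volume form $\Omega_t$ on $X_t$.
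\end{lem}
\proof
Start from a Fubini-Study form plus $\sqrt{-1}\,dt\wedge d\bar t$, and let
$\phi$ be a real analytic potential for it near $O$.
We claim that, after subtracting a pluriharmonic function, $\phi$ vanishes
along $O$ together with $d\phi$, and has positive definite normal Hessian.
This is clear if $O$ is a point. If $O$ is a circle, real analytic
functions on $O$ extend holomorphically in $z_0$, so we can remove the
1-jet of $\phi$ along $O$. With $z'=(z_1,\dots,z_n)$, the quadratic part at
a point of $O$ is then
\[
a\bigl(\log|z_0|+\re\, l(z')\bigr)^2+H(z')+\re\, q(z'),
\]
where $l$ is linear, $H$ is Hermitian and $q$ is quadratic. Here $a$ and
$H$ are positive since $\phi$ is strictly plurisubharmonic.
Removing $\re\,q$ in the same way proves the claim.

Let $\phi_0=\sum|z_i|^2$, with $|z_0|^2$ replaced by $(\log|z_0|)^2$ in the
case of a circle. For small $c,\delta>0$, a regularized maximum of $c\phi_0$
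and $\phi-\delta$ equals $c\phi_0$ near $O$ and $\phi-\delta$ away from $O$.
This defines $\omega$, and the tori near $O$ are Lagrangian since $\phi_0$
is rotation invariant. Finally, $\eta$ is $\bigwedge dz_i/z_i$ times a
unit which is constant on $O$. So the phase of $\Omega_t$ is almost
constant on $L$, which gives the last assertion.\qed\\

We call a neighborhood of $O$ in which the lemma holds an \emph{SYZ chart}.

\begin{defn}
A \emph{wall} in an SYZ chart consists of a nonzero $\nu\in\Z^{n+1}$, a
nonempty open set $P\subset\R^{n-1}$, and real analytic embeddings
$a_t\colon P\to B$ for all small $t\neq0$, such that:
\begin{itemize}
\item For every $s\in P$, an SYZ torus over $a_t(s)$ bounds a holomorphic
disk in $X_t$, along whose boundary $z_i$ has winding number $\nu_i$.
\item As $t\to0$, the maps $a_t$ converge in $C^1$ to an affine embedding
into a rational hyperplane of $B$ parallel to $\nu$.
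\end{itemize}
\end{defn}
These disks are nonconstant and have Maslov index zero.
We prove the following.

\begin{thm}\label{thm:main}
For a maximal degeneration, the following are equivalent.
\begin{enumerate}
\item $X_t$ is not an \'etale quotient of an abelian variety.
\item Some model has a two dimensional stratum which is not flat.
\item Some model has an SYZ chart containing a wall.
\end{enumerate}
\end{thm}

Here we prove that (3) implies (1). Suppose $A\to X_t$ is an \'etale cover
by an abelian variety. A disk bounded by an SYZ torus $L$ lifts to a disk in
$A$, bounded by a torus $L'$ covering $L$. By Lemma \ref{lem:lag}, the class
of $L'$ in $H_n(A,\Q)=\bigwedge^nH_1(A,\Q)$ is nonzero. So
$\pi_1(L')\to\pi_1(A)$ is injective and $\pi_2(A,L')=0$.
Thus the disk has area zero, and it is constant.

\begin{rem}
Quotients cannot be avoided in the definition of flatness.
Let $E=\C^*/t^{\Z}$, and divide $E^3$ by the free involution
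$(x,y,z)\mapsto(-x,y^{-1},z^{-1})$. The quotient has trivial canonical
bundle and no wall, although its affine structure has monodromy of order 2
around a locus of codimension 2.
\end{rem}

\section{Affine lines on two dimensional strata}\label{sec:lines}
Let $S$ be a two dimensional stratum. The curve $D_S$ is a cycle of rational
curves in the smooth locus of $S$ (it is connected by
\cite[Proposition 4.37]{Ko}).
At a point of $S^\circ$, the local cover $S'$ is smooth or Du Val. Let
$\tilde S'$ be its minimal resolution. The group $\mu$ acts on it
preserving a volume form, so the stabilizers are cyclic subgroups of
$SL_2$. The quotients $[\tilde S'/\mu]$ glue to a smooth orbifold
$\mathcal S$ over $S^\circ$. In this section we prove the following.

\begin{prop}\label{prop:line}
If $S$ is not flat, there is a proper algebraic immersion
$f\colon\A^1\to\mathcal S$.
\end{prop}

The domain $\A^1$ has no orbifold point here. So a $(-1)$-curve meeting
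$D_S$ once does not suffice in general, as it may pass through several
orbifold points.

Adding $D_S$ to the coarse space of $\mathcal S$, we obtain a crepant
partial resolution of $S$ with singularities of type $A$. If the coarse
space of $\mathcal S$ is covered by a torus, then it is affine. In this
case all $S'$ are smooth, and $S$ is flat. So it suffices to prove the next
lemma.

\begin{lem}
Let $S$ be a projective surface with singularities of type $A$, and let
$D\sim-K_S$ be a cycle of rational curves (possibly an irreducible nodal
curve) in its smooth locus. Let $\mathcal U$ be the smooth orbifold,
with isolated orbifold points, associated to $U=S\setminus D$.
Then either $U$ has a finite quasi-\'etale cover by a torus, or there is a
proper immersion $\A^1\to\mathcal U$.
\end{lem}
\proof
Let $\tilde S$ be the minimal resolution. It is a rational surface.
We use the following observation.
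\begin{itemize}
\item[$(\ast)$] Let $\Gamma\subset\tilde S$ be a smooth rational curve
meeting $D$ in one point. Suppose it meets the exceptional curves at most
once, transversally, and either in an end of a chain or in the middle of an
$A_3$ chain. Then the required immersion exists.
\end{itemize}
Indeed, suppose $\Gamma$ meets the $i$-th curve over $\C^2/\mu_{r+1}$ at the
origin of $\Gamma\setminus D=\A^1_s$. The coordinates of $\C^2$ have orders
$\frac{i}{r+1}$ and $1-\frac{i}{r+1}$ in $s$. In our cases one of them is
$\frac1e$ for an integer $e$, and $s=u^e$ gives the immersion.

Suppose $S$ is smooth. After blowing up nodes of $D$, it is obtained from a
toric pair by blowing up smooth points of the boundary
\cite[Proposition 1.3]{GHK}. So either $U$ is a torus, or the last
exceptional curve satisfies $(\ast)$.

In general, we use descending induction on $K_S^2\leq9$.
We may replace $S$ by a quasi-\'etale cover. Assume $S$ is singular, and
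contract a $K_S$-negative extremal ray.\\

\noindent
{\bf Case 1: A curve is contracted.}
If the curve lies in $D$, it is a $(-1)$-curve. Contracting it keeps $U$ and
increases $K_S^2$. Otherwise its strict transform $\Gamma$ is a
$(-1)$-curve with $D\cdot\Gamma=1$, and together with the exceptional
$(-2)$-curves it spans a negative definite lattice. So it meets them at most
once, in an end of a chain, and $(\ast)$ applies.\\

\noindent
{\bf Case 2: $S$ is a conic bundle over $\PP^1$.}
A singular fiber in $\tilde S$ consists of a single $(-1)$-curve, of
multiplicity 2, and $(-2)$-curves of type $2A_1$ or $D_r$, $r\geq3$.
Of the latter, only $D_3=A_3$ is allowed, and then $(\ast)$ applies to the
$(-1)$-curve. So let all singular fibers have type $2A_1$.
The horizontal part of $D$ has degree 2 and is ramified at each of them.
Hence it is irreducible, and its normalization has exactly 2 branch points.
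A smooth fiber over a branch point is tangent to $D$, and satisfies
$(\ast)$. If both fibers are singular, the double cover of $\PP^1$ branched
at these points induces a quasi-\'etale cover of $S$ which is smooth.\\

\noindent
{\bf Case 3: $S$ is a del Pezzo surface of Picard number 1.}
If the $(-2)$-curves do not span a primitive sublattice of
$\mathrm{Pic}\,\tilde S$, then $S$ has a nontrivial cyclic quasi-\'etale
cover, which has larger $K^2$. Otherwise they span $K_{\tilde S}^\perp$.
As the singularities have type $A$, either $\tilde S=\mathbb F_2$, or
$K_S^2=6$ and the type is $A_2+A_1$, or $K_S^2=5$ and the type is $A_4$
(compare \cite{MZ}).

In the last two cases, we can choose the standard basis $h,e_i$ of
$\mathrm{Pic}\,\tilde S$ so that the $(-2)$-curves are $e_i-e_{i+1}$ and
$h-e_1-e_2-e_3$. The class $h-e_1$ defines a ruling with exactly one
singular fiber. The only horizontal $(-2)$-curve is the section $e_1-e_2$,
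which is an end of its chain. Also $D$ is irreducible, since
$\mathrm{Pic}\,S=\Z K_S$. One of the 2 branch points of the normalization
of $D$ lies under a smooth fiber, and this fiber satisfies $(\ast)$.
On $\mathbb F_2$, the curve $D$ contains no fiber, and the fiber through a
node of $D$ satisfies $(\ast)$.\qed

\section{Disks of Maslov index zero}\label{sec:disks}
Here we prove that (2) implies (3) in Theorem \ref{thm:main}.
Let $S$ be a non-flat two dimensional stratum, and take $f$ from
Proposition \ref{prop:line}. Its closure meets $D_S$ in a point
$o=f(\infty)$. Take an SYZ chart with $o\in O$.
We number the coordinates so that $z_2,\dots,z_n$ are equations of the
components $X_2,\dots,X_n$ containing $S$.
Then $z_0,z_1$ are coordinates on $S$.

\subsection{Deformation of a large disk}
Let $G=(\C^*)^{n-1}$, and consider the Seifert $G$-bundle
\[
\mathrm{Spec}_{\X}\bigoplus_{a\in\Z^{n-1}}\cO_\X(a_2X_2+\dots+a_nX_n).
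\]
The canonical sections of $\cO(X_i)$ give functions $x_i$ on it. Write
$x^m=\prod_{i\geq2}x_i^{m_i}$. Over the complement of the other components
of $X_0$, the function $t/x^m$ is a unit. Let $Y$ be the locus where it
equals 1. We obtain a family
\[
x\colon Y\to\C^{n-1},\qquad
Y_\epsilon=X_t\quad\text{for }\epsilon\in(\C^*)^{n-1},\ t=\epsilon^m .
\]
Let $G_1=\{g\in G\mid g^m=1\}$. Over a point of $S^\circ$, take equations
$x_i'$ of the components in the local cover, which are eigenfunctions of
$\mu$ with $t=(x')^m$. Then $Y$ is the free quotient $(G_1\times\X')/\mu$,
with $x=g\,x'$. So over $S^\circ$ the fiber $Y_0$ has a resolution
$\tilde Y_0$, locally given by $(G_1\times\tilde S')/\mu$. It is a
principal $G_1$-bundle over $\mathcal S$. Such bundles are trivial on
$\A^1$, so $f$ lifts to an algebraic immersion into $\tilde Y_0$, which we
also write by $f$.

Over the SYZ chart, the functions
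\[
w=(z_0,z_1,z_2/x_2,\dots,z_n/x_n)
\]
identify each fiber of $x$ with an open subset of the group
$T=\{w^m=1\}\subset(\C^*)^{n+1}$. Let $\mathfrak t$ be its Lie algebra.
Let $u$ be a coordinate on $\A^1$ and $\zeta=1/u$. Near $\zeta=0$, we have
\[
w(f(\zeta))=w_*\,\zeta^\nu\exp h^*(\zeta),
\]
where $w_*\in T$, $\nu\in\Z^{n+1}$, and $h^*$ is a holomorphic
$\mathfrak t$-valued function with $h^*(0)=0$. Here $\nu_1>0$. Moreover
$\nu_0>0$ if $O$ is a point, and $\nu_0=0$ if $O$ is a circle.
Rescaling $u$, we assume that this holds for $|\zeta|\leq2$, and that this
disk is mapped close to $o$. Put $\mathbb D=\{|u|\leq1\}$.

\begin{lem}\label{lem:inner}
There are linearly independent vectors $b^2,\dots,b^n\in\Z_{>0}^{n-1}$ with
the following property. Put $\epsilon_i(y)=\prod_jy_j^{b^j_i}$.
Then there are a neighborhood $\mathcal V$ of $\mathbb D\times\{0\}$ in
$\C\times\C^{n-1}$ and maps
\[
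\Phi_y\colon\mathcal V\to Y_{\epsilon(y)},
\]
holomorphic in all variables for small $y\in\C^{n-1}$, such that $\Phi_0$
lifts to a local biholomorphism $\mathcal V\to\tilde Y_0$ extending $f$.
\end{lem}
\proof
Finitely many points of $\mathbb D$ are mapped to singular points of $Y_0$.
Near such a point, $Y$ is the pull-back of $x'\colon\X'\to\C^{n-1}$ by
$(g,\epsilon)\mapsto g^{-1}\epsilon$. The map $x'$ is a deformation of the Du
Val singularity $S'$. Its general fiber is smooth, since $\X'$ is smooth
over $t\neq0$. So it is induced from the versal deformation, and the
discriminant pulls back to a nonzero function $\delta$.

Choose a positive weight for which each of these finitely many functions has
a unique monomial of lowest weight, and take the $b^j$ close to its ray.
Then $\delta(g^{-1}\epsilon(y))$ is a monomial in $y$ times a unit.
Recall that the versal deformation has a simultaneous minimal resolution over
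a finite cover of its base, which is \'etale off the discriminant
\cite{Sl}. After multiplying the $b^j$ by a sufficiently divisible integer,
the classifying map lifts to this cover where $\prod y_j\neq0$, and then
everywhere by Riemann's extension theorem. So near each of our points, the
family $\{Y_{\epsilon(y)}\}$ is dominated by a family which is smooth over
the $y$-space and has central fiber $\tilde Y_0$. The two agree near the
smooth points of $Y_0$.

Gluing the germs of these families along the immersed disk, we obtain a
complex manifold containing a neighborhood of $\mathbb D$ in $\A^1$ as a
submanifold, with a submersion $y$ and a map to $Y$. This submanifold has a
Stein neighborhood \cite{Siu}. On it we extend $u$, and choose $n-1$
functions vanishing on the disk which, together with $y$, give a frame of
its conormal bundle. These functions are coordinates near $\mathbb D$, and
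they define $\Phi_y$.\qed

\subsection{Adjusting the boundary}
Now we attach a long annulus $\rho\leq|\zeta|\leq1$ which ends on an SYZ
torus. We work in Banach spaces of functions whose values on $|\zeta|=1$ have
absolutely convergent Fourier series. For a $\mathfrak t$-valued function
$h=\sum_{j\geq0}h_j\zeta^j$ and a small real number $\rho$, put
\[
R_\rho h=-\sum_{j\geq1}\bar h_j\,\rho^{2j}\zeta^{-j}.
\]
The operator $R_\rho$ is real analytic in $\rho$, and $R_0=0$. For $\rho>0$,
the real part of $h+R_\rho h$ on $|\zeta|=\rho$ is the constant $\re\,h_0$.
Consider the equation
\begin{equation}\label{eq:match}
w(\Phi_y(F))=w_*\,\zeta^\nu\exp(h+R_\rho h)\qquad\text{on }|\zeta|=1,
\end{equation}
for $h$ and a holomorphic map $F\colon\mathbb D\to\mathcal V$.
At $(y,\rho)=(0,0)$, it has the solution $F(u)=(u,0)$, $h=h^*$.

\begin{lem}\label{lem:ift}
This solution extends to a real analytic family of solutions, for all small
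$(y,\rho)$.
\end{lem}
\proof
Let $\mathcal E$ be the bundle on $\PP^1$ which is $f^*T_{\tilde Y_0}$ on
$\A^1$, and is trivialized by $\mathfrak t$ near $\zeta=0$.
The linearization of (\ref{eq:match}) in $(F,h)$ is the \v Cech
differential of $\mathcal E$ for the two closed disks bounded by
$|\zeta|=1$. Its kernel and cokernel are $H^0(\mathcal E)$ and
$H^1(\mathcal E)$. The action of $G_1$ gives an exact sequence
\[
0\to\cO^{\,n-2}\to\mathcal E\to\mathcal F\to0,
\]
where $\mathcal F$ is $f^*T_{\mathcal S}$, extended by the frame
$z_0\partial_{z_0},z_1\partial_{z_1}$. The form $\eta_S$ trivializes
$\det\mathcal F$. The log tangent bundle $\cO(1)$ of $(\PP^1,\{\zeta=0\})$
is a subbundle of $\mathcal F$, because $f$ is an immersion into
$\mathcal S$ and $\nu_1\neq0$. The quotient is $\cO(-1)$. Hence
$H^1(\mathcal E)=0$, and the implicit function theorem applies.\qed\\

Given $t$, we write
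\[
|y_j|=|t|^{s_j}\quad(j\geq2),\qquad\rho=|t|^{s_1},
\]
and fix the arguments of the $y_j$ so that $\epsilon(y)^m$ has the argument
of $t$. The condition $\epsilon(y)^m=t$ defines a simplex in the positive
variables $s_2,\dots,s_n$. Let $P$ be a relatively compact convex open
subset of the product of this simplex with an interval $0<s_1<\kappa$.
It has dimension $n-1$. For small $\kappa$, we have
$|\epsilon_i(y)|\rho^{-|\nu_i|}\to0$ uniformly on $P$ as $t\to0$.
Hence, for the solutions of Lemma \ref{lem:ift}, the formula
\[
z=(1,1,\epsilon_2(y),\dots,\epsilon_n(y))\cdot
w_*\,\zeta^\nu\exp(h+R_\rho h),\qquad\rho\leq|\zeta|\leq1,
\]
defines an annulus in $X_t$ inside the SYZ chart.
By (\ref{eq:match}), it glues with $\Phi_y\circ F$ to a holomorphic disk.
The boundary has winding numbers $\nu$, and lies on an SYZ torus over
\[
a_t(s)=s_1\nu+\sum_{j\geq2}s_j\,(0,0,b^j)
+\frac{\log|w_*|+\re\,h_0(y,\rho)}{\log|t|}.
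\]
The last term tends to zero, and so do its derivatives in $s$, which are
$O(|y|+\rho)$. The remaining part is a rational affine map, and it is
injective since $\nu_1\neq0$. So $a_t$ is an embedding for small $t$, and we
have obtained a wall.\qed

\section{Degenerations with flat strata}\label{sec:flat}
It remains to prove that (1) implies (2). Throughout this section,
\emph{we assume that all two dimensional strata of all models are flat}.
We write $\hat c_2$ for the orbifold second Chern class of a reflexive
sheaf on a klt variety (see \cite[Section 2]{LT}), and $\Omega_W(\log D)$
for the sheaf of reflexive logarithmic 1-forms.

\subsection{Toric quotients}
We use the following case of \cite[Theorem 1.2]{BMSZ}.
\begin{itemize}
\item[$(\diamondsuit)$] Let $(Y,D)$ be a projective lc pair of dimension
$k$, with $D$ reduced and $K_Y+D\sim0$. If the components of $D$ satisfy $k$
independent relations modulo linear equivalence, then $(Y,D)$ is a toric
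pair.
\end{itemize}

\begin{lem}\label{lem:tq}
Let $(W,D)$ be a projective lc pair with $W$ klt, $D$ reduced and
$K_W+D\sim0$. Suppose $W\setminus D$ has a finite quasi-\'etale cover by a
torus. Then $(W,D)$ is a quasi-\'etale Galois quotient of a projective toric
pair. Hence:
\begin{enumerate}
\item Every curve in $W$ is numerically a nonnegative combination of one
dimensional lc centers. In particular, every nonzero effective
$\Q$-Cartier divisor meets one of them.
\item $\hat c_2(\Omega_W(\log D))=0$.
\end{enumerate}
\end{lem}
\proof
By purity, the Galois closure of the cover is again a torus. Dividing it by
the translations in the Galois group, we write $W\setminus D=T/\Gamma$,
where $\Gamma$ acts faithfully on the character lattice of $T$.
The normalization $Y$ of $W$ in $\C(T)$ is toric by $(\diamondsuit)$,
applied to the divisors of the characters. An element of $\Gamma$ which
fixes a toric divisor pointwise has unipotent linear part, so it is trivial.
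Thus $Y\to W$ is quasi-\'etale. Both assertions hold on $Y$, and descend to
$W$.\qed\\

Our goal is the following. A set of negative dimension is understood to be
empty.

\begin{prop}\label{prop:all}
Every stratum $W$ of every model is a toric quotient, and
$\dim(N\cap W)\leq\dim W-3$.
\end{prop}

This holds for $\dim W\leq2$. In the next three subsections we fix $k\geq3$,
assume the proposition for all strata of dimension less than $k$ in all
models, and prove it in dimension $k$.

\subsection{Flops do not reach the boundary}
\begin{lem}\label{lem:flop}
Let $\X\xrightarrow{g}\mathfrak Z\xleftarrow{g^+}\X^+$ be an extremal flop
between models, such that $\Exc(g)$ and $\Exc(g^+)$ contain no stratum.
Then:
\begin{enumerate}
\item $\Exc(g)$ does not meet $\Sigma$, and likewise for $g^+$.
\item If $W$ is a stratum of dimension $k$, then $W\dashrightarrow W^+$ is
an isomorphism between neighborhoods of $D_W$ and $D_{W^+}$.
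\item If a $\Q$-divisor $H$ on $\X$ contains no stratum, this isomorphism
identifies $H|_W$ and $H^+|_{W^+}$ near the boundary.
\end{enumerate}
\end{lem}
\proof
No one dimensional stratum is contracted. So by Lemma \ref{lem:tq}(1), the
maps $g$ and $g^+$ are finite on all strata of dimension less than $k$.

(1) Suppose $y\in\Exc(g)$ lies on a one dimensional stratum $\ell$.
Then $y\in\ell^\circ$. Let $Q$ be a stratum, minimal among those which
contain a contracted curve through $y$. It contains $\ell$, and
$\dim Q\geq3$. Let $h$ be the birational map from $Q$ to the normalization of
$g(Q)$, and let $F$ be its fiber through $y$. By minimality, $y$ is an
isolated point of $F\cap D_Q$. This set is connected
\cite[Theorem 5.48]{KM}, so $F\cap D_Q=\{y\}$.

Take a component $X_j$ containing $\ell$ but not $Q$. It is positive on a
curve in $F$ through $y$, so it is $g$-ample. As it meets $F$ only at $y$,
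we have $\dim F=1$. Moreover, $\omega_Q=\cO(-D_Q)$ is invertible along $F$,
since $\X$ is snc at $y$. Let $\Gamma$ be a component of $F$ through $y$.
From $R^1h_*\omega_Q=0$ we get $H^1(\Gamma,\cO_\Gamma(-D_Q))=0$, and hence
$D_Q\cdot\Gamma\leq1$. But $\dim Q-1\geq2$ components of $D_Q$ pass through
$y$, a contradiction. The same argument applies to $g^+$.

(2) Suppose a curve $\Gamma\subset W$ contracted by $g$ meets a component
$X_j\not\supset W$. It is not contained in $X_j$, so $X_j$ is $g$-ample.
Then $X_j^+$ is negative on the curves contracted by $g^+$, and contains
them all. Since $g^+$ is finite on $W^+\cap X_j^+$, it is finite on $W^+$.
So $W^+$ is the normalization of $g(W)$, and we get a morphism
$h\colon W\to W^+$. Write
\[
h^*(X_j^+|_{W^+})=X_j|_W+E.
\]
The divisor $E$ is effective, $\Q$-Cartier, and contained in $\Exc(g)$.
It is negative on $\Gamma$, so it contains $\Gamma$ and meets $D_W$.
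Applying Lemma \ref{lem:tq}(1) to a component of $D_W$, we see that $E$ meets
$\Sigma$. This contradicts (1).

Thus no contracted curve in $W$ meets $D_W$, and by symmetry the same holds
for $W^+$. So near their boundaries, both map isomorphically to the
normalization of $g(W)$.

(3) By the negativity lemma, the difference of the two divisors is effective
up to sign. It is supported in $\Exc(g)$. If it met $D_W$, it would meet
$\Sigma$ as before.\qed

\subsection{Moving an ample divisor into the boundary}
Fix a model $\X$, a relatively ample divisor $M$, and a stratum $W$ of
dimension $k$. Put $D=D_W$.

\begin{lem}\label{lem:free}
Let $E\sim_\Q M|_W$ be an effective $\Q$-divisor. There is a stratum
$(W_1,D_1)$ of a model, with a crepant birational morphism to $(W,D)$
inducing $W_1^\circ\cong W^\circ$, such that the following holds.
The closure $E_1$ of $E|_{W^\circ}$ in $W_1$ is $\Q$-Cartier and contains no
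stratum, and $|rE_1|$ has no base point on $D_1$ for sufficiently divisible
$r$.
\end{lem}
\proof
By Serre vanishing, $E$ is the restriction of an effective $\Q$-divisor
$H_0\sim_\Q M$ on $\X$. Let $H$ be its horizontal part.
Take a log resolution of $(\X,\Delta+H_0)$ which is an isomorphism at the
generic point of $W$. As its boundary, take the strict transform of $\Delta$
plus all exceptional divisors, and run the MMP over $\X$. It ends with a
model $\X_1\to\X$ which extracts only lc places \cite[Theorem 4.1]{F}.
For small $\varepsilon>0$, its finitely many steps remain negative when we add
$\varepsilon$ times the strict transform of $H$ to the boundary.
So $(\X_1,\Delta_1+\varepsilon H_1)$ is dlt, and $H_1$ contains no stratum.

As $\X$ is $\Q$-factorial, the exceptional locus of $\X_1\to\X$ is a divisor.
Its image is a union of strata not containing $W$, so it misses $W^\circ$.
The strict transform $W_1$ of $W$ therefore has $W_1^\circ=W^\circ$, and
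$H_1|_{W_1}=E_1$.

Now run the $(K_{\X_1}+\Delta_1+\varepsilon H_1)$-MMP with scaling over $C$.
The divisor $H_1$ is ample on the generic fiber, and the pair becomes klt
after subtracting a small multiple of the central fiber. So by \cite{BCHM}
this MMP ends with a model on which the transform of $H_1$ is semiample.
At each step, the contracted curves lie in the central fiber and in the
transform of $H_1$. So the step is a flop as in Lemma \ref{lem:flop}, where
the condition on $\Exc(g^+)$ holds since discrepancies increase.
The sections of $rH_1$ do not change under flops. By
Lemma \ref{lem:flop}(2) and (3), their restrictions generate $\cO(rE_1)$
along $D_1$.\qed

\begin{lem}\label{lem:move}
We have $M|_W\sim_\Q A+Z$, where $A$ and $Z$ are effective $\Q$-divisors,
the support of $A$ is $D$, and $Z$ is disjoint from $D$.
\end{lem}
\proof
For $E$ as in Lemma \ref{lem:free}, let $R_E$ be the ring of rational
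functions on $W$ whose poles on $W^\circ$ lie in $E$, and which have
nonnegative order at every lc place of $(W,D)$. Since $E_1$ contains no
stratum,
\[
R_E=\bigcup_rH^0(W_1,rE_1).
\]
If $R_E=\C$, then $E_1$ is disjoint from $D_1$ by Lemma \ref{lem:free}.
So it suffices to find $E$ with $R_E=\C$ whose support contains $D$.
We do this in 2 steps.

First, $K_W=-D$ is not pseudoeffective. By \cite{BCHM}, the MMP with scaling
of $M$ on a small $\Q$-factorialization of $W$ ends with a Mori fiber space.
There is a rational $\tau>0$ such that $M|_W+\tau K_W$ is trivial on its
fibers and is $\Q$-linearly equivalent to an effective divisor $E'$.
General complete intersection curves in the general fibers give a covering
family of curves in $W$ which meet $D$ and are disjoint from $E'$. Put
\[
E=\tau D+E',
\]
and take $W_1$ from Lemma \ref{lem:free}. For sufficiently divisible $r$, the
system $|rE_1|$ defines a dominant rational map $p\colon W_1\dashrightarrow V$
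to a normal projective variety whose function field is the fraction field
of $R_E$. It is a morphism near $D_1$. There is an effective ample divisor
$B_0$ on $V$ with $rE_1\geq p^*B_0$, and equality holds near $D_1$.
The functions in $R_E$ are constant on the curves of the covering family, and
these curves meet $D_1$. So some component $S$ of $D_1$ maps onto $V$.

For the second step, we may assume $\dim V>0$.
The stratum $S$ is a toric quotient. Let $Y\to S$ be its toric cover, and
let $Y\to V'\to V$ be the Stein factorization. Then $Y\to V'$ is a toric
morphism, and the pull-back of $B_0$ to $V'$ is equivalent to an effective
invariant divisor. Pushing it down, and replacing $r$ and $B_0$ by multiples,
we get an effective divisor
\[
B_1=B_0+\dv\varphi,\qquad\varphi\in\C(V),
\]
each of whose components is the image of a stratum in $D_1$.
Note that $\varphi\in H^0(rE_1)$. So
\[
E^\sharp=E+\tfrac1r\dv_W\varphi\ \geq\ \tau D.
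\]
We claim $R_{E^\sharp}=\C$. Let $\psi\in R_{E^\sharp}$. For large $j$ we have
$\psi\varphi^j\in R_E$, so $\psi\in\C(V)$. Near $D_1$, the poles of $\psi$
lie in $p^*B_1$. Since $D_1$ maps onto $V$, the poles of $\psi$ on $V$ lie in
$B_1$. But a component of $B_1$ is the image of a stratum, and an lc place
centered on this stratum restricts on $\C(V)$ to a positive multiple of the
order along the component. So $\psi$ has no pole on $V$, and it is
constant.\qed

\subsection{Proof of Proposition \ref{prop:all}}
Take $A$ from Lemma \ref{lem:move}. It is $\Q$-Cartier, and it is ample on its
own support. So there is a birational morphism $W\to\bar W$ to a normal
variety, which is an isomorphism near $D$, such that $A$ is ample on
$\bar W$ \cite[Theorem III.4.2]{H}. It is an isomorphism outside a finite
subset of the affine variety $\bar W\setminus D$.
The pair $(\bar W,D-\varepsilon A)$ is klt and log Fano.

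By induction, $\dim(N\cap D)\leq k-4$. Cut $\bar W$ by $k-3$ general members
of a very ample system $|rA|$. The resulting threefold misses $N\cap D$.
So near its intersection with $D$, the local covers make $(W,D)$ an snc
orbifold pair, and $\Omega_W(\log D)$ an orbifold vector bundle.
On the threefold, a general member of $|rA|$ close to the divisor $rA$ lies
in this neighborhood, and is homologous there to $rA$.
Write $A=\sum a_iD_i$. The restriction of $\Omega_W(\log D)$ to $D_i$ is an
extension of $\cO$ by $\Omega_{D_i}(\log D_{D_i})$, and the orbifold charts
of $D_i$ are quasi-\'etale by Lemma \ref{lem:cover}.
Hence, by Lemma \ref{lem:tq}(2),
\begin{equation}\label{eq:c2}
\hat c_2(\Omega_{\bar W}(\log D))\cdot A^{k-2}
=\sum_ia_i\,\hat c_2(\Omega_{D_i}(\log D_{D_i}))\cdot A^{k-3}=0.
\end{equation}

On a log smooth pair with pseudoeffective log canonical class, every quotient
of the log cotangent bundle has pseudoeffective determinant \cite{CP}.
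We apply this to a log resolution of $(\bar W,D)$, with all exceptional
divisors added to the boundary. Since $\Omega_{\bar W}(\log D)$ has trivial
determinant, it follows that it is $A$-semistable.
By \cite[Theorem 1.4]{LT}, a semistable reflexive sheaf on a projective klt
variety, with trivial determinant and satisfying (\ref{eq:c2}), is flat on
the smooth locus. The smooth locus of a klt log Fano variety has finite
fundamental group \cite{Br}. So there is a quasi-\'etale cover
$Y\to\bar W$ on which $\Omega_Y(\log D_Y)$ is trivial.

We use the extension theorems of \cite{GKKP}. A reflexive 1-form on the klt
variety $Y$ extends to a resolution, so it vanishes, as $Y$ is log Fano.
Thus our $k$ logarithmic forms have independent residues along $D_Y$.
They extend to logarithmic forms on a log resolution, and the residue
divisor of such a form is cohomologous to zero. The resolution has
irregularity zero, so we get $k$ independent relations among the components of
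$D_Y$ modulo linear equivalence. By $(\diamondsuit)$, the pair $(Y,D_Y)$ is
toric. By Lemma \ref{lem:tq}, we can write $\bar W\setminus D=T/\Gamma$.

The morphism $W^\circ\to T/\Gamma$ is crepant, and is an isomorphism outside a
finite set. Since $T/\Gamma$ is $\Q$-factorial, it is an isomorphism unless it
contracts a divisor to a point. A crepant divisor over a quotient singularity
corresponds to an element of age 1, and its center is the image of the fixed
locus of this element \cite{IR}. Here the linear part of the element is an
integral matrix, so its age is half the codimension of its fixed locus.
The center would then have dimension $k-2>0$.
Hence $W^\circ=T/\Gamma$, and $W$ is a toric quotient.

Finally, $W^\circ$ is affine, so every positive dimensional component of
$N\cap W$ meets the $\Q$-Cartier divisor $D$. This gives
$\dim(N\cap W)\leq k-3$.\qed

\subsection{Proof of the theorem}
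Take any model $\X$, with a relatively very ample divisor $M$.
By Proposition \ref{prop:all}, we have $\dim N\leq n-3$. So the threefold cut
out by $n-2$ general members of $|M|$ misses $N$, and
$\Omega_\X(\log\Delta)$ is an orbifold vector bundle along it.
On this threefold, $X_t$ is homologous to $\sum m_iX_i$.
As in (\ref{eq:c2}), we obtain
\[
c_2(X_t)\cdot M^{n-2}
=\sum_im_i\,\hat c_2(\Omega_{X_i}(\log D_{X_i}))\cdot M^{n-2}=0.
\]
The Ricci-flat K\"ahler metric in the class $c_1(M)$, which exists by
\cite{Y}, is therefore flat. So $X_t$ is an \'etale quotient of an abelian
variety. This shows that (1) implies (2), and completes the proof of
Theorem \ref{thm:main}.\qed

\end{document}
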